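\documentclass[a4paper,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lemma}[Prop]{Lemma}
\newtheorem{Cor}[Prop]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Prop]{Definition}
\newtheorem{Ex}[Prop]{Example}
\newtheorem{Rmk}[Prop]{Remark}
\newcommand{\C}{\mathbf C}
\newcommand{\F}{\mathbf F}
\newcommand{\A}{\mathbf A}
\newcommand{\PP}{\mathbf P}
\newcommand{\K}{\mathbf K}
\newcommand{\E}{\mathcal E}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\sHom}{\mathcal H\!om}
\newcommand{\Ss}{\operatorname{SS}}
\newcommand{\CC}{\operatorname{CC}}
\newcommand{\CF}{\operatorname{CF}}
\newcommand{\Ob}{\operatorname{Ob}}

\title{Equivalences of constructible derived categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
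We prove that a non-uniruled smooth projective complex variety of dimension at least $2$ is determined, as a scheme, by its triangulated category of constructible sheaves. No tensor product, $t$-structure, enhancement or integral kernel is assumed. This constructible Bondal--Orlov theorem settles, for these varieties, the reconstruction problem in the Fourier--Mukai theory proposed by Koll\'ar, Lieblich, Olsson and Sawin. It extends to $\PP^1$-fibrations over non-uniruled varieties, but not to $\PP^2$-bundles or to Fano varieties.
\end{abstract}

\section*{Introduction}
Fix a field $k$. For a complex variety $X$, write $D(X)=D^b_c(X(\C),k)$ for the bounded derived category of sheaves of $k$-vector spaces with algebraically constructible cohomology. We regard $D(X)$ as a bare $k$-linear triangulated category, and ask how much of $X$ it remembers.

\begin{thm}\label{main}
Let $X$ and $Y$ be smooth connected projective complex varieties, with $n=\dim X\geq2$. Assume that $X$ admits a dominant rational map to a non-uniruled variety of dimension at least $n-1$. If $D(X)\simeq D(Y)$, then $X$ and $Y$ are isomorphic as schemes.
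\end{thm}

The hypothesis holds whenever $X$ is not uniruled, for instance if $K_X$ is nef. It also holds for every surface that is not rational.

For coherent sheaves, Bondal and Orlov \cite{BO} proved reconstruction when $K_X$ or $-K_X$ is ample, and Mukai \cite{Muk} showed that it can fail when $K_X$ is trivial. Koll\'ar, Lieblich, Olsson and Sawin reconstructed proper normal complex varieties of dimension at least $2$ from the \emph{abelian} category of constructible \'etale sheaves \cite[Thm.~5.4.1]{KLOS}. They raised the question of constructible analogues of Balmer's theorem and of the theory of Fourier--Mukai transforms \cite[\S1, \S5.4]{KLOS}. Gallauer \cite{Gal} took up the first, recovering the Zariski topology from the derived category with its \emph{tensor product}. Theorem~\ref{main} concerns the second, where neither structure is available. We know of no earlier result of this kind for $D(X)$. Related results treat coherent $\mathcal D$-modules on abelian varieties \cite{Fav} and arbitrary sheaves on graphs and topological surfaces \cite{Harr}.

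With finite coefficients the conclusion is also sufficient.

\begin{cor}\label{etale}
Let $X$ and $Y$ be as in Theorem~\ref{main}, and let $\ell$ be a prime. The triangulated categories $D^b_c(X_{\textup{\'et}},\F_\ell)$ and $D^b_c(Y_{\textup{\'et}},\F_\ell)$ are equivalent if and only if $X\cong Y$ as schemes.
\end{cor}

A second result needs no condition on rational curves, and serves as a substitute for Orlov's representability theorem. Write $\delta_y$ for the skyscraper sheaf at $y$, and $Y^\sigma$ for the conjugate of $Y$ by a field automorphism $\sigma$ of $\C$.

\begin{thm}\label{kernel}
Let $X$ and $Y$ be smooth connected projective complex varieties, one of which has dimension at least $2$, and let $\Phi\colon D(Y)\to D(X)$ be an equivalence. There is an automorphism $\sigma$ of $\C$ such that
\[
K(y,x)=\chi\big((\Phi\delta_y)_x\big)
\]
is a constructible function on $Y^\sigma\times X$. Moreover, $\dim X=\dim Y$, and exactly one component of the characteristic cycle of $K$ dominates $T^*X$. Up to the antipodal map, it is the graph of a birational map $T^*Y^\sigma\dashrightarrow T^*X$ preserving the Liouville forms. In particular, $X$ and $Y^\sigma$ are stably birational.
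\end{thm}

Theorem~\ref{main} fails for curves, and for no $n\geq3$ can $n-1$ be replaced by $n-2$. The anticanonical half of the Bondal--Orlov theorem has no constructible analogue either. These counterexamples are given in Section~\ref{proofs}. We do not decide the case of rational surfaces.

\subsection*{Strategy of proof}
As in the coherent setting, we study the objects $E_y=\Phi\delta_y$. They are not known to form a family, and $\Phi$ need not respect the ground field. So the first task is to recover algebraic families from the category.

In Section~\ref{bounded} we show that boundedness of a set of complexes is categorical. We measure complexes by their cohomology on general linear sections, as is done in \cite{SFFK}. It follows that the $E_y$ are parametrised by a variety (Section~\ref{set}). We then characterise pencils by incidence, as in \cite{KLOS}, and thereby interpret the ground field of $Y$ in that of $X$. A theorem of Poizat supplies $\sigma$ (Section~\ref{field}). This use of model theory follows a pattern due to Zilber \cite{Zil}.

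The kernel $K$ is orthogonal for the Euler form. Hence a weighted sum of squares of multiplicities in its characteristic cycle equals $1$, which gives Theorem~\ref{kernel} (Section~\ref{cotangent}). Under the hypothesis of Theorem~\ref{main}, the resulting contact transformation comes from a birational map $Y^\sigma\dashrightarrow X$. Finally, we compute limits of the $E_y$ along curves inside the triangulated category, and deduce that this map is defined everywhere (Section~\ref{limits}).

\subsection*{Notation and conventions}
Varieties are complex and may be disconnected, but $X$ and $Y$ are always smooth, connected and projective. Points are closed points. Functors on sheaves are derived, and equivalences are $k$-linear and exact. A property is \emph{categorical} if equivalences preserve it. The dimension of a complex or graded vector space is the total dimension of its cohomology.

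For $Z\subseteq X$ locally closed, $k_Z$ is the constant sheaf on $Z$ extended by zero. The space $\Hom^*(F,\delta_x)$ is dual to the stalk of $F$ at $x$, and $\Hom^*(\delta_x,F)$ is the costalk. If $Z$ is closed with dualising complex $\omega_Z$, then $\Hom^*(F,\omega_Z)$ is dual to $H^*(Z,F)$.

We identify the points and subvarieties of $Y$ and $Y^\sigma$ through the isomorphism of schemes $Y\cong Y^\sigma$. This identification need not be continuous for the classical topology. It does preserve Euler integrals and characteristic cycles of constructible functions, which have algebraic definitions \cite{Ken}.

\section{Characteristic cycles}
We collect the facts that we need from \cite{GM,KS,Sch}. Let $M$ be a smooth variety and $F\in D(M)$. The singular support $\Ss(F)$ is a finite union of conormal varieties $T^*_ZM$ of irreducible closed subsets $Z$. The complex $F$ is constructible for an algebraic Whitney stratification if and only if $\Ss(F)$ lies in the union of the conormal bundles of the strata.

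The \emph{Morse group} $\mu_Z(F)$ is the stalk of the vanishing cycles of $F$ for a holomorphic function whose differential meets $T^*_ZM$ transversally at a general point. It is nonzero exactly when $T^*_ZM\subseteq\Ss(F)$. With the usual shift, $\mu_Z$ is $t$-exact for the perverse $t$-structure. It has dimension $r$ on the intersection complex of a local system of rank $r$ on a dense open subset of $Z$.

Every element of the group $\CF(M)$ of constructible functions has the form $\chi_F\colon x\mapsto\chi(F_x)$. The formula $\CC(\chi_F)=\sum_Z\chi(\mu_ZF)[T^*_ZM]$ identifies $\CF(M)$ with the free abelian group on the conormal varieties. We also use the following.
\begin{enumerate}[label=(M\arabic*)]
\item\label{euler} For $F,G\in D(X)$ we have $\sum(-1)^i\dim\Hom^i(F,G)=\langle\chi_F,\chi_G\rangle$, where $\langle\varphi,\varphi'\rangle=\int_X\varphi\varphi'\,d\chi$. This holds because Verdier duality does not change $\chi_F$.
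\item\label{functorial} The map $\CC$ commutes with exterior products and proper direct images. It commutes with non-characteristic pullback along a map of relative dimension $d$, up to the sign $(-1)^d$ \cite[\S9.4]{KS}, \cite{Sab}.
\item\label{tensor} If $(z,\zeta)\in\Ss(F\otimes G)$, then there are sequences $(z_i,\zeta_i)\in\Ss(F)$ and $(z_i',\zeta_i')\in\Ss(G)$ with $z_i,z_i'\to z$ and $\zeta_i+\zeta_i'\to\zeta$ in local coordinates \cite[Rmk.~6.2.8, Cor.~6.4.5]{KS}.
\item\label{nearby} Let $C$ be a smooth curve, $C^\circ\subseteq C$ a dense open subset, and $c_0\in C\setminus C^\circ$. Let $\E\in D(C^\circ\times X)$ be constructible for a Whitney stratification whose strata are submersive over $C^\circ$. Then the singular support of the nearby cycles $\psi\E$ at $c_0$ is the fibre over $c_0$ of the closure of $\bigcup_{c\in C^\circ}\{c\}\times\Ss(\E_c)$ in $C\times T^*X$.
\end{enumerate}
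For \ref{nearby}, $t$-exactness reduces us to the case that $\E[1]$ is perverse. Then the cycles $\CC(\chi_{\E_c})$ are effective, and their limit is $\CC(\chi_{\psi\E})$ by \cite[\S4]{Sab} or \cite[\S5]{Gin}.

\section{Bounded families}\label{bounded}
We show that boundedness is categorical (Proposition~\ref{boundedness}), and that categorical conditions in bounded families are constructible (Lemma~\ref{tame}).

\begin{Def}
A \emph{family of stratifications} $\mathcal S$ of $X$ over a smooth variety $P$ is an algebraic Whitney stratification of $P\times X$ whose strata are submersive over $P$. Let $D_p\subseteq D(X)$ consist of the complexes that are constructible for the induced stratification of $\{p\}\times X$.

A set of objects of $D(X)$ is \emph{bounded} if there are such a family and an integer $N$ for which each object lies in some $D_p$ and has all stalks of dimension at most $N$.
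\end{Def}

By Thom's first isotopy lemma, $\mathcal S$ is locally topologically trivial over $P$. Along a path from $p$ to $p'$, every object of $D_p$ therefore extends uniquely to a complex on $[0,1]\times X$ that is constructible for the pulled back stratification. This defines an equivalence $D_p\to D_{p'}$, called \emph{transport}. It is compatible with refinement of $\mathcal S$. Verdier's generic triviality theorem \cite{Ver} gives two further facts.
\begin{enumerate}[label=(V\arabic*)]
\item\label{V1} Given a variety $P$ and finitely many constructible subsets of $P\times X$, there is a finite partition of $P$ into smooth locally closed subvarieties whose disjoint union carries a family of stratifications compatible with these subsets.
\item\label{V2} Given a morphism $Q\to P$ and a finite constructible partition of $Q$, there is a finite constructible partition of $P$ such that every path within a piece of $P$ lifts, from any given starting point, to a path within a piece of $Q$.
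\end{enumerate}

\begin{Prop}\label{boundedness}
A set $\mathcal B$ of objects of $D(X)$ is bounded if and only if
\[
\sup_{F\in\mathcal B}\dim\Hom^*(F,G)<\infty\quad\text{for every }G\in D(X).
\]
In particular, boundedness is categorical.
\end{Prop}

\begin{proof}
Suppose that $\mathcal B$ is bounded, and fix $G$. By \ref{V1}, each $F\in\mathcal B$ is constructible together with $G$ for a stratification belonging to one of finitely many topological types. Triangulating these bounds $\dim\Hom^*(F,G)$ in terms of the numbers of simplices and the dimensions of the stalks.

For the converse, embed $X\subsetneq\PP^s$ and put $\|F\|=\sum_Z\deg Z\cdot\dim\mu_Z(F)$. Let $L_\bullet$ be a flag of linear subspaces, with $L_j$ of codimension $j$, that is general with respect to $F$. Put $h_j=\dim H^*(X\cap L_j,F)$. We claim that
\begin{equation}\label{morse}
\|F\|\leq4\sum\nolimits_jh_j.
\end{equation}
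Fix $j\leq\dim X$. Blowing up $L_{j+2}$ in $L_j$ gives a general pencil $f\colon\widetilde L_j\to\PP^1$ with $L_{j+1}$ as a general fibre. Let $F'$ be the direct image under $f$ of the pullback of $F$. Its general stalk has dimension $h_{j+1}$, and $\dim H^*(\PP^1,F')=h_j+h_{j+2}$. If $0$ and $\infty$ are general points, then $H^*(\PP^1\setminus\{\infty\},\{0\};F')$ is the direct sum of the vanishing cycles of $F'$. Their total dimension is thus at most $h_j+2h_{j+1}+h_{j+2}$. On the other hand, each $Z$ of dimension $j$ with $\mu_Z(F)\neq0$ meets $L_j$ transversally in $\deg Z$ general points. These are isolated stratified critical points of $f$, and each contributes a summand $\mu_Z(F)$ to the vanishing cycles. Summing over $j$ gives \eqref{morse}.

Now assume the condition on $\Hom$ spaces. Any countable subset of $\mathcal B$ admits a common general flag. Taking $G=\bigoplus_j\omega_{X\cap L_j}$, we see from \eqref{morse} that $\|F\|$ is bounded on every countable subset. Hence $\|F\|\leq N$ on $\mathcal B$ for some $N$.

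Each $\Ss(F)$ then consists of the conormal varieties of at most $N$ subvarieties of degree at most $N$. Applying \ref{V1} to Chow varieties gives a family of stratifications such that each $F\in\mathcal B$ lies in some $D_p$. By $t$-exactness of Morse groups, $F$ is an iterated extension of at most $N$ shifted simple perverse sheaves in $D_p$, each of generic rank at most $N$. Deligne's construction by direct images and truncations bounds the stalks of these in terms of the rank and the topological type of the stratification. There are finitely many types, so $\mathcal B$ is bounded.
\end{proof}

\begin{Def}
Let $\Ob(\mathcal S)$ be the set of pairs $(p,F)$, where $F$ is an isomorphism class in $D_p$. Given families $\mathcal S_i$ over $P_i$, a subset of $\prod_{i=1}^r\Ob(\mathcal S_i)$ is \emph{tame} if $\prod P_i$ has a finite constructible partition such that the subset is stable under transport along all paths within a piece.
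\end{Def}

For example, a bound on the dimensions of stalks is a tame condition. A single object is a tame set for a family over a point, so fixed objects may appear in tame conditions.

\begin{Lemma}\label{tame}
\begin{enumerate}[label=\textup{(\arabic*)}]
\item A condition on $(F_1,\dots,F_r)$ that depends only on the graded vector spaces $\Hom^*(F_i,F_j)$ and their composition laws is tame.
\item Tame sets are stable under Boolean operations, under products, and under projections forgetting a factor $\Ob(\mathcal S_i)$.
\item The image of a tame set in $\prod P_i$ is constructible.
\end{enumerate}
\end{Lemma}

\begin{proof}
By \ref{V1}, the $r$ families have a common refinement over the pieces of a partition of $\prod P_i$. Transport for this refinement is a single equivalence inducing all $r$ transports. This proves (1).

In (2), Boolean operations and products are clear, since paths can be reversed. For a projection, use \ref{V2} to lift a path, and transport the forgotten object along the lift.

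For (3), refine the partition into irreducible locally closed pieces. These are path connected, so the image is a union of pieces.
\end{proof}

\section{Underlying set}\label{set}
From now on, $\Phi\colon D(Y)\to D(X)$ is an equivalence with quasi-inverse $\Psi$. Put $E_y=\Phi\delta_y$ and $\varphi_y=\chi_{E_y}$. We will parametrise the $E_y$ by a variety (Proposition~\ref{parameter}).

\begin{Lemma}\label{isometry}
There is a bijective isometry $T\colon\CF(Y)\to\CF(X)$ with $T\chi_F=\chi_{\Phi F}$. The functions $\varphi_y$ are orthonormal. If $L\subseteq T^*X$ is a closed algebraic subset of dimension at most $\dim X$, then $\Ss(E_y)\subseteq L$ for only finitely many $y$.
\end{Lemma}

\begin{proof}
Pairing a function with $\chi_{\delta_x}$ evaluates it at $x$. By \ref{euler}, $\CF(X)$ is therefore the quotient of $K_0(D(X))$ by the radical of the Euler form. This gives the first two statements. For the last, $L$ contains only finitely many conormal varieties, so the relevant $\varphi_y$ are linearly independent elements of a group of finite rank.
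\end{proof}

\begin{Lemma}\label{points}
Let $\mathcal B\subseteq D(Y)$ be bounded. There are finitely many objects $G_i\in D(Y)$ such that the graded vector spaces $\Hom^*(F,G_i)$ determine whether an object $F\in\mathcal B$ is isomorphic to some $\delta_y$.
\end{Lemma}

\begin{proof}
Embed $Y$ in a projective space. Choose a family of stratifications for $\mathcal B$, over a base $Q$ of dimension $d$. For each $q\in Q$, the flags that are not transversal to the stratification over $q$ form a constructible set of positive codimension. By a dimension count, we can choose $2d+1$ flags of which at most $d$ fail to be transversal for any given $q$.

We claim that $F\in\mathcal B$ is some $\delta_y$ if and only if
\begin{enumerate}[label=(\alph*)]
\item $H^*(Y,F)$ is $k$ in degree $0$; and
\item for at least $d+1$ of the flags, $H^*(Y\cap L_j,F)=0$ for all $j\geq1$.
\end{enumerate}
If $F=\delta_y$, then (b) holds because a transversal $L_j$ with $j\geq1$ misses $y$. Conversely, one of the flags in (b) is transversal. If the support of $F$ had dimension $e\geq1$, then $L_e$ would meet it in a nonempty finite set of points with nonzero stalks, contradicting (b). So the support is finite, and (a) gives $F\cong\delta_y$. We may take for the $G_i$ the complexes $\omega_{Y\cap L_j}$, $j\geq0$.
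\end{proof}

\begin{Prop}\label{parameter}
There are a family of stratifications $\mathcal S$ of $X$ over a smooth variety $P$ and a surjection of sets $\rho\colon P\to Y$ such that:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $E_{\rho(p)}\in D_p$, and transport along any path from $p$ to $p'$ takes $E_{\rho(p)}$ to $E_{\rho(p')}$;
\item the function $(p,x)\mapsto\varphi_{\rho(p)}(x)$ is constructible on $P\times X$.
\end{enumerate}
\end{Prop}

\begin{proof}
The $\delta_y$ form a bounded set, hence so do the $E_y$ by Proposition~\ref{boundedness}. Choose a family $\mathcal S_0$ over $P_0$ and an integer $N$ witnessing this. Let $\mathcal B$ be the set of all objects in the various $D_p$ with stalks of dimension at most $N$. Then $\Psi\mathcal B$ is bounded. By Lemmas~\ref{points} and \ref{tame}, the set
\[
P=\{(p,E_y): E_y\in D_p\}\subseteq\Ob(\mathcal S_0)
\]
is tame. After replacing $P_0$ by the disjoint union of the pieces of a partition, we may assume that $P$ is stable under all transports.

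The fibres of $P\to P_0$ are finite by Lemma~\ref{isometry}, and transport makes $P$ a covering space of $P_0$. By the Riemann existence theorem, $P$ is a finite \'etale $P_0$-scheme. Pull back $\mathcal S_0$ to $P$, and put $\rho(p,E_y)=y$. Then (1) holds by construction. It implies that the function in (2) is locally constant on the strata.
\end{proof}

\section{Ground field}\label{field}
In this section we assume $\dim Y\geq2$, and show that $\rho$ is algebraic up to a field automorphism.

Call a subset of $Y^r$ \emph{definable} if its preimage in $P^r$ is constructible. The diagonal is definable by Proposition~\ref{parameter}(2). Thus $\rho$ interprets the set $Y$ in the ground field of $X$. All uses of the word `definable' refer to this field, with parameters allowed. Every constructible subset $Z\subseteq Y$ is definable, because $1_Z(\rho(p))=\langle\varphi_{\rho(p)},T1_Z\rangle$. The difficulty lies with subsets of $Y^r$ for $r\geq2$.

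\begin{Def}
A \emph{good function} is a nonconstant morphism $w\colon U_w\to\A^1$ on a dense open subset of $Y$, all of whose nonempty fibres are connected.
\end{Def}

\begin{Lemma}\label{pencil}
If $w$ is good, then the relation $w(y)=w(y')$ on $U_w$ is definable.
\end{Lemma}

\begin{proof}
Write $U=U_w$. Consider the following conditions on $F\in D(Y)$:
\begin{enumerate}[label=(\alph*)]
\item $\Hom(k_U,F)$ is $1$-dimensional;
\item for every $y$, composition with a generator of this space is an injection $\Hom^*(F,\delta_y)\to\Hom^*(k_U,\delta_y)$.
\end{enumerate}
Condition (b) says that the generator is surjective on the cohomology of all stalks. Then $F$ is a quotient sheaf of $k_U$, so $F=k_Z$ for a closed subvariety $Z\subseteq U$. Condition (a) says that $Z$ is nonempty and connected. Conversely, every such $k_Z$ satisfies (a) and (b).

The sheaves $k_{w^{-1}(t)}$ form a bounded set, hence so do their images under $\Phi$. Choose a family $\mathcal S'$ and an integer $N$ for these images, and let $\mathcal B$ consist of all objects occurring in $\Ob(\mathcal S')$ with stalks of dimension at most $N$. Since $\Psi\mathcal B$ is bounded, the closed subsets $Z\subseteq U$ with $k_Z\in\Psi\mathcal B$ have closures of bounded degree. So they belong to one constructible family. Hence there is an integer $m$ such that each $w(Z)$ is either finite or omits at most $m$ values.

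Fix distinct $t_1,\dots,t_{m+2}\in\C$. On a connected $Z$ of this kind, $w$ is constant if and only if
\begin{enumerate}[label=(\alph*),resume]
\item $Z$ meets at most one of the fibres $w^{-1}(t_i)$.
\end{enumerate}
Since the fibres of $w$ are connected, $w(y)=w(y')$ holds if and only if some $F\in\Psi\mathcal B$ satisfies (a), (b) and (c) and has nonzero stalks at $y$ and $y'$.

Now apply $\Phi$. The last statement is built from conditions on morphisms between $\Phi F$, the objects $E_y$, and the fixed objects $\Phi k_U$ and $\Phi k_{w^{-1}(t_i)}$. Its quantifiers range over a tame subset of $\Ob(\mathcal S')$ and over the tame set $\{(p,E_{\rho(p)})\}\subseteq\Ob(\mathcal S)$. By Lemma~\ref{tame}, it defines a constructible subset of $P\times P$.
\end{proof}

We will use Poizat's theorem that an infinite field interpretable in an algebraically closed field is definably isomorphic to that field \cite[Thm.~4.15]{Poi}.

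\begin{Prop}\label{sigma}
There is an automorphism $\sigma$ of $\C$ such that $\rho\colon P\to Y^\sigma$ has constructible graph. Consequently, $K(y,x)=\varphi_y(x)$ is constructible on $Y^\sigma\times X$.
\end{Prop}

\begin{proof}
Embed $Y$ nondegenerately in a projective space, and choose general linear forms $s_0,s_1,s_2$. They define a surjection from the complement of their base locus in $Y$ onto $\PP^2$. Put $u=s_1/s_0$ and $v=s_2/s_0$. Each of $u$, $v$, $u+v$ and $u/v$ is given by a general pencil of hyperplane sections. Since $\dim Y\geq2$, each becomes good once we remove the polar member and the finitely many singular members of its pencil. Thus each domain is the preimage of the complement of finitely many lines of a pencil in $\PP^2$.

Let $\K$ denote the ground field of $Y$. By Lemma~\ref{pencil}, its cofinite subset $u(U_u)$ is a definable quotient of $U_u$. Adding finitely many points, we make $\K$ a definable \emph{set} for which $u\colon U_u\to\K$ is definable. We will repeatedly use the following observation.
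\begin{itemize}
\item[$(*)$] Let $w$ be good, and let $Z\subseteq U_w$ be a constructible subset such that $w(Z)$ is infinite and $w|_Z\colon Z\to\K$ is definable. Then $w\colon U_w\to\K$ is definable.
\end{itemize}
Indeed, $Z$ meets all but finitely many fibres of $w$. Lemma~\ref{pencil} defines $w$ on the fibres that meet $Z$, and the others can be named by parameters.

On the loci $\{u=v\}$, $\{v=0\}$ and $\{v=1\}$, the functions $v$, $u+v$ and $u/v$ respectively agree with $u$. By $(*)$, all three are definable. Therefore addition and division in $\K$ are definable on a Zariski dense open subset $O\subseteq\K^2$.

For $c\in\K$, the image of $\{v=u+c\}$ under $(u,v)$ is the graph of translation by $c$, up to finitely many points. So each translation is definable. In the same way, multiplication by each $c\neq0$ is definable. Finitely many additive translates of $O$ cover $\K^2$, and finitely many multiplicative translates cover $(\K^\times)^2$. Hence addition and division are definable everywhere. Poizat's theorem now gives a definable field isomorphism $\sigma\colon\K\to\C$.

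Next, every good function $w$ is definable. It is algebraically independent of $u$ or of $v$, say of $u$. For general $c$, it takes infinitely many values on $\{w=u+c\}$, so $(*)$ applies. Thus $\sigma\circ w\circ\rho$ has constructible graph.

Finally, fix $y_0\in Y$ and choose general affine coordinates $w_1,\dots,w_s$ on the ambient projective space. The level set of $w_i$ through $y_0$ is a general hyperplane section through $y_0$, so it is smooth and connected. Hence each $w_i$ is good on a neighbourhood of $y_0$, and $\rho\colon P\to Y^\sigma$ has constructible graph over a neighbourhood of $y_0$. Finitely many such neighbourhoods cover $Y$. The statement on $K$ follows from Proposition~\ref{parameter}(2) and the surjectivity of $\rho$.
\end{proof}

\begin{Rmk}\label{symmetric}
By Lemma~\ref{isometry}, we also have $K(y,x)=\chi_{\Psi\delta_x}(y)$. So constructibility of $K$ on $Y^\sigma\times X$ is symmetric in $\Phi$ and $\Psi$, with $\sigma$ replaced by $\sigma^{-1}$. In particular, it holds as soon as one of $X$ and $Y$ has dimension at least $2$. The same lemma gives
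\[
T\varphi(x)=\int_Y K(y,x)\varphi(y)\,d\chi,\qquad T^{-1}\varphi'(y)=\int_X K(y,x)\varphi'(x)\,d\chi.
\]
\end{Rmk}

\section{Cotangent bundle}\label{cotangent}
We now assume that $K$ is constructible on $Y^\sigma\times X$, and we read off a contact transformation from it, in the spirit of \cite[Ch.~VII]{KS}. The computations only involve constructible functions, so we write $Y$ for $Y^\sigma$ until the end of Proposition~\ref{contact}.

Choose a complex $\mathcal K$ on $Y\times X$ with $\chi_{\mathcal K}=K$, and put $\Sigma=\Ss(\mathcal K)$. Define
\[
a\colon\Sigma\to T^*X,\quad(y,\eta,x,\xi)\mapsto(x,\xi),\qquad
b\colon\Sigma\to T^*Y,\quad(y,\eta,x,\xi)\mapsto(y,-\eta).
\]
As $\Sigma$ is conic Lagrangian, the Liouville forms satisfy $a^*\lambda_X=b^*\lambda_Y$. Let $m$ be the locally constant function on the smooth locus of $\Sigma$ given by the multiplicities of $\CC(K)$.

\begin{Lemma}\label{transform}
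We have $\dim X=\dim Y=:n$. Over every sufficiently small dense open subset $\Omega\subseteq T^*X$, the map $a$ is finite \'etale, $b$ is \'etale on $a^{-1}\Omega$, and
\[
\CC(T\varphi)|_\Omega=(-1)^n\,a_*\big(m\cdot b^*\CC(\varphi)\big)\quad\text{for all }\varphi\in\CF(Y).
\]
\end{Lemma}

\begin{proof}
By symmetry, we may suppose $\dim Y\leq\dim X$ when proving the first statement. Then $\dim\Sigma\leq\dim T^*X$. So $a$ is finite \'etale over some dense open $\Omega$, with $a^{-1}\Omega$ empty if the inequality is strict. If the dimensions are equal, then $a^*d\lambda_X=b^*d\lambda_Y$ shows that $b$ is \'etale on $a^{-1}\Omega$.

Choose a dense open $U\subseteq Y$ over which the strata of a Whitney stratification adapted to $\mathcal K$ are submersive. Then $\Sigma$ contains no point $(y,\eta,x,0)$ with $y\in U$ and $\eta\neq0$. After shrinking $\Omega$, we may assume that $a^{-1}\Omega$ lies over $U$. These choices do not depend on $\varphi$.

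Write $\varphi=\chi_F$, and let $G$ be the tensor product of $\mathcal K$ with the pullback of $F$. Then $T\varphi$ is the direct image of $\chi_G$. By \ref{functorial}, $\CC(T\varphi)|_\Omega$ is computed by intersecting $\CC(\chi_G)$ with $Y\times\Omega$, where $Y\subseteq T^*Y$ is the zero section.

Suppose that $(y,0,\theta)\in\Ss(G)$ with $\theta\in\Omega$. By \ref{tensor}, there are $\gamma_i\in\Sigma$ with $a(\gamma_i)\to\theta$ whose base points in $Y$ tend to $y$. Since $a$ is proper over $\Omega$, a subsequence converges to a point of $a^{-1}\Omega$ over $y$. If $\dim Y<\dim X$, there is no such point, so $\CC(T\varphi)|_\Omega=0$ for all $\varphi$. This is absurd, because $T$ is surjective and $\Omega$ meets a general cotangent fibre.

So the dimensions are equal, and we have shown that $y\in U$. Over $U\times X$, the complex $G$ is a non-characteristic pullback of $\mathcal K\boxtimes F$ along a map of relative dimension $-n$. By \ref{functorial} and the projection formula, $(-1)^n\CC(T\varphi)|_\Omega$ is the pushforward of the intersection of $\CC(K)\times\CC(\varphi)$ with the locus where the two covectors on $Y$ are opposite. Since $b$ is \'etale, this intersection is $m\cdot b^*\CC(\varphi)$.
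\end{proof}

\begin{Prop}\label{contact}
Exactly one component $\Gamma$ of $\CC(K)$ dominates $T^*X$. It has multiplicity $\pm1$, and both $a|_\Gamma$ and $b|_\Gamma$ are birational.
\end{Prop}

\begin{proof}
Lemma~\ref{transform} also applies to $T^{-1}$, over a dense open $\Omega'\subseteq T^*Y$. Since $\Sigma$ and $m$ are invariant under multiplication by $-1$, the formula for $T^{-1}$ is obtained by interchanging $a$ and $b$. Shrink $\Omega$ so that $b(a^{-1}\Omega)\subseteq\Omega'$. Put
\[
W=\{(\gamma,\gamma')\in a^{-1}\Omega\times\Sigma: b(\gamma)=b(\gamma')\},
\]
and let $a_1=a(\gamma)$ and $a_2=a(\gamma')$. Then $a_1\colon W\to\Omega$ is finite \'etale and $a_2$ is \'etale. Moreover, $a_1^*\lambda_X=a_2^*\lambda_X$. The identity $TT^{-1}=1$, applied to the indicator function of a point $x$, gives
\begin{equation}\label{unit}
[T^*_xX]|_\Omega=a_{1*}\big(m(\gamma)m(\gamma')\cdot a_2^*[T^*_xX]\big).
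\end{equation}

Let $\tau\colon T^*X\to X$ be the projection. Suppose that $\tau a_1=\tau a_2$ identically on a connected component of $W$. This common map is a submersion, so $a_1^*\lambda_X=a_2^*\lambda_X$ forces $a_1=a_2$. Hence $\gamma=\gamma'$ on that component. On every other component, $\tau a_1=\tau a_2$ defines a proper closed subset.

Choose $\theta\in\Omega$ outside the images of these subsets under $a_1$, and take $x=\tau(\theta)$. Near $\theta$, only the pairs with $\gamma=\gamma'$ contribute to \eqref{unit}. We conclude that
\[
1=\sum_{\gamma\in a^{-1}(\theta)}m(\gamma)^2.
\]
So $\CC(K)$ has a unique component $\Gamma$ dominating $T^*X$, its multiplicity is $\pm1$, and $a|_\Gamma$ has degree $1$. It dominates $T^*Y$ as well, and the symmetric argument shows that $b|_\Gamma$ has degree $1$.
\end{proof}

\begin{Cor}\label{birational}
Assume that there is a dominant rational map $r\colon X\dashrightarrow R$ with $R$ not uniruled and $\dim R\geq n-1$. Then there is a birational map $g\colon Y^\sigma\dashrightarrow X$ such that, for general $y\in Y$ and $x\in X$,
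\[
T^*_{g(y)}X\subseteq\Ss(\Phi\delta_y),\qquad T^*_{g^{-1}(x)}Y\subseteq\Ss(\Psi\delta_x).
\]
\end{Cor}

\begin{proof}
Let $\kappa\colon T^*Y^\sigma\dashrightarrow T^*X$ be the birational map given by $\Gamma$. By Lemma~\ref{transform}, for general $y$ the closure of $\kappa(T^*_yY^\sigma)$ is a component $T^*_{Z_y}X$ of $\CC(\varphi_y)$.

The dominant map $r\tau\kappa$ is constant on a general cotangent fibre. Otherwise the lines in these fibres would give a rational curve through a general point of $R$. So $r$ is constant on $Z_y$. If $\dim Z_y>0$, then $\dim R=n-1$ and $Z_y$ is the closure of a component of a fibre of $r$. All the $T^*_{Z_y}X$ then lie in the closure of the generically defined subbundle $r^*T^*R$, which has dimension $2n-1$. This contradicts the dominance of $\kappa$.

Hence $Z_y$ is a point, and $\kappa$ descends to a rational map $g$. As $\kappa$ is birational and takes general fibres birationally onto fibres, $g$ is birational. This gives the first inclusion. The second follows from Lemma~\ref{transform} for $T^{-1}$.
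\end{proof}

\section{Indeterminacy locus}\label{limits}
It remains to show that $g$ is a morphism. Constructible functions cannot detect this: interchanging two points of $X$ induces an isometry of $\CF(X)$. We use instead the difference between $!$-extension and $*$-extension. We continue to assume that $K$ is constructible on $Y^\sigma\times X$, and that $n\geq2$.

\begin{Lemma}\label{boundary}
Let $C$ be a smooth connected projective curve, $\pi\colon C\to Y^\sigma$ a nonconstant morphism, and $C^\circ\subseteq C$ a dense open subset. Let $\E\in D(C^\circ\times X)$ be constructible for a family of stratifications over $C^\circ$, with $\E_c\cong E_{\pi(c)}^{\oplus e}$ for all $c\in C^\circ$. Write $j\colon C^\circ\times X\to C\times X$ for the inclusion. For each $c_0\in C\setminus C^\circ$, the complex
\[
N_{c_0}=(j_*\E)|_{\{c_0\}\times X}
\]
is a finite direct sum of shifts of objects $E_y$ with $y\in\pi(C)$.
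\end{Lemma}

\begin{proof}
Let $p$ and $q$ be the projections of $C^\circ\times X$ to $X$ and $C^\circ$. Put $A_!=p_!\E$ and $A_*=p_*\E$. The cone of $A_!\to A_*$ is $\bigoplus_{c_0}N_{c_0}$. It suffices to show that $\Psi$ takes this cone to a complex supported on a finite subset of $\pi(C)$.

Fix $y\in Y$, and let $S_y=\pi^{-1}(y)\cap C^\circ$. By adjunction,
\begin{align*}
\Hom^*(A_!,E_y)&=H^*\big(C^\circ,q_*\sHom(\E,p^!E_y)\big),\\
\Hom^*(E_y,A_*)&=H^*\big(C^\circ,q_*\sHom(p^*E_y,\E)\big).
\end{align*}
The costalks at $c$ of the two complexes on the right are $\Hom^*(\E_c,E_y)$ and $\Hom^*(E_y,\E_c[-2])$. For the latter we use that $\E$ is locally topologically trivial over $C^\circ$. Both vanish unless $c\in S_y$, so both complexes are supported on $S_y$. Hence
\begin{equation}\label{stalks}
\Hom^*(A_!,E_y)=\bigoplus_{c\in S_y}\Hom^*(\E_c,E_y),\qquad
\Hom^*(E_y,A_*)=\bigoplus_{c\in S_y}\Hom^*(E_y,\E_c[-2]).
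\end{equation}
Both spaces have dimension $e\cdot\#S_y$. Off the closed curve $\pi(C)$, the stalks of $\Psi A_!$ and the costalks of $\Psi A_*$ vanish. So both complexes are supported on $\pi(C)$.

The first isomorphism in \eqref{stalks} is induced by the restriction maps $A_!\to\E_c$, and these factor through $A_*$. Therefore
\[
\Hom^*(A_*,E_y)\to\Hom^*(A_!,E_y)
\]
is surjective. At all but finitely many $y\in\pi(C)$, the stalk and costalk of $\Psi A_*$ have the same dimension. At those points this surjection is an isomorphism by \eqref{stalks}. Thus $\Psi A_!\to\Psi A_*$ is an isomorphism on all but finitely many stalks.
\end{proof}

\begin{Prop}\label{morphism}
Let $g\colon Y^\sigma\dashrightarrow X$ be a rational map with $T^*_{g(y)}X\subseteq\Ss(E_y)$ for general $y$. Then $g$ is a morphism.
\end{Prop}

\begin{proof}
Let $\rho$ be as in Proposition~\ref{parameter}. Its graph in $P\times Y^\sigma$ is constructible, being defined by the condition $\varphi_{\rho(p)}=K(y,-)$. Choose a smooth irreducible locally closed subvariety $V$ of the graph for which the projection $\pi\colon V\to Y^\sigma$ is quasi-finite and dominant. Pull back $\mathcal S$ to $V$. After shrinking $V$, we may assume that $g$ is defined and the given inclusion holds at all points of $\pi(V)$.

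Let $\mathcal L\subseteq V\times T^*X$ be the union of the relative conormal bundles of the strata. Its fibre over $v$ has dimension $n$ and contains $\Ss(E_{\pi(v)})$. By flattening \cite[Thm.~5.2.2]{RG} and resolution of singularities, after shrinking $V$ again, there is a smooth projective compactification $\overline V$ such that
\begin{itemize}
\item $\pi$ and $g\pi$ extend to morphisms on $\overline V$; and
\item the closure $\overline{\mathcal L}\subseteq\overline V\times T^*X$ has fibres of dimension at most $n$.
\end{itemize}
Let $Y_0$ be the finite set of points whose fibre under $\pi\colon\overline V\to Y^\sigma$ contains a divisor.

Fix $c_0\in\overline V$, and put $y_0=\pi(c_0)$ and $x_0=g\pi(c_0)$. We claim that
\begin{equation}\label{claim}
T^*_{x_0}X\subseteq\Ss(E_y)\quad\text{for some }y\in Y_0\cup\{y_0\}.
\end{equation}
Let $L$ be the fibre of $\overline{\mathcal L}$ over $c_0$. By Lemma~\ref{isometry}, the set $Y_1=\{y:\Ss(E_y)\subseteq L\}$ is finite. The fibres of $\pi$ over $Y_1\setminus(Y_0\cup\{y_0\})$ have codimension at least $2$ and do not contain $c_0$. So a general complete intersection curve $C\subseteq\overline V$ through $c_0$ is smooth and connected, meets $V$, and satisfies
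\begin{equation}\label{avoid}
\pi(C)\cap Y_1\subseteq Y_0\cup\{y_0\}.
\end{equation}
Let $C^\circ$ be obtained from $C\cap V$ by removing $c_0$ and one more point.

There is a complex $\E'$ on $C^\circ\times X$, constructible for $\mathcal S$, with fibres $E_{\pi(c)}$. To construct it, cover the open Riemann surface $C^\circ$ by two open sets which, together with their intersection, are finite disjoint unions of discs. Over each disc, trivialise the stratification and take the constant family on one of the $E_{\pi(c)}$. By Proposition~\ref{parameter}(1), these complexes have the required fibres and are isomorphic over the intersection. With only two open sets there is no cocycle condition, and they glue by a Mayer--Vietoris cone.

By \ref{nearby}, the nearby cycles at $c_0$ satisfy $T^*_{x_0}X\subseteq\Ss(\psi\E')\subseteq L$. So $H=H^*(\mu_{\{x_0\}}\psi\E')$ is nonzero, and it carries a monodromy operator. Since $C^\circ$ has a second puncture, there is a local system on $C^\circ$ whose local monodromy at $c_0$ is the dual representation $H^\vee$. Let $\E$ be the tensor product of $\E'$ with this local system.

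Lemma~\ref{boundary} applies to $\E$. The complex $N=N_{c_0}$ is the fibre of $M-1$ on $\psi\E$, where $M$ is the monodromy. In particular $\Ss(N)\subseteq L$. The cohomology of $\mu_{\{x_0\}}\psi\E$ is $H\otimes H^\vee$, which has a nonzero invariant vector. Thus $\mu_{\{x_0\}}(N)\neq0$, that is, $T^*_{x_0}X\subseteq\Ss(N)$. By Lemma~\ref{boundary}, some shift of an $E_y$ with $y\in\pi(C)$ is a summand of $N$ and satisfies $T^*_{x_0}X\subseteq\Ss(E_y)\subseteq L$. Then $y\in Y_1$, and \eqref{avoid} proves \eqref{claim}.

Each $\Ss(E_y)$ contains only finitely many cotangent fibres. So \eqref{claim} shows that $g\pi(\pi^{-1}(y_0))$ is finite for every $y_0$. This set is the fibre over $y_0$ of the closure of the graph of $g$. That closure is therefore finite and birational over the smooth variety $Y^\sigma$, hence isomorphic to it.
\end{proof}

\section{Proofs of main theorems}\label{proofs}

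\begin{proof}[Proof of Theorem~\ref{kernel}]
Proposition~\ref{sigma} and Remark~\ref{symmetric} give $\sigma$. The dimensions agree by Lemma~\ref{transform}. Proposition~\ref{contact} gives the birational map, which preserves the Liouville forms because $a^*\lambda_X=b^*\lambda_Y$. The last statement holds because $T^*X$ is birational to $X\times\A^n$, and likewise for $Y^\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $\sigma$ as in Theorem~\ref{kernel} and $g\colon Y^\sigma\dashrightarrow X$ as in Corollary~\ref{birational}. By Proposition~\ref{morphism}, $g$ is a morphism. By Remark~\ref{symmetric}, the same proposition applies to $\Psi$, the automorphism $\sigma^{-1}$, and the conjugate $X^{\sigma^{-1}}\dashrightarrow Y$ of $g^{-1}$. So $g^{-1}$ is a morphism too. Hence $X\cong Y^\sigma$, which is isomorphic to $Y$ as a scheme.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{etale}]
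An isomorphism of schemes induces an equivalence of the \'etale categories. Conversely, these categories are equivalent to $D(X)$ and $D(Y)$ for $k=\F_\ell$ \cite[\S6.1.2]{BBD}. Every additive functor between them is $\F_\ell$-linear, so Theorem~\ref{main} applies.
\end{proof}

We close by showing that the hypotheses of Theorem~\ref{main} are needed.

\begin{Ex}
Two smooth projective curves of the same genus are homeomorphic in the classical topology. A homeomorphism preserves finite sets, so it induces an equivalence of constructible derived categories.
\end{Ex}

\begin{Ex}
Let $V$ be a vector bundle of rank $d+1\geq2$ on a smooth connected projective variety $S$. Then $D(\PP(V))\simeq D(\PP(V^\vee))$. This is a relative form of a classical Radon transform; see for example \cite{Mar}. We recall the argument.

Let $j$ be the inclusion of the complement of the incidence divisor in $\PP(V)\times_S\PP(V^\vee)$. Compose the transforms with kernels $j_!k$ and $j_*k$, in either order. At a pair of distinct points of a fibre, the stalk of the composite kernel is $H^*(\A^d,\A^{d-1})=0$. Along the diagonal, the composite kernel is the constant sheaf with stalk $H^*_c(\A^d)=k[-2d]$. So both composites are shifts.

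Let $S$ be an abelian variety of dimension $n-2\geq1$, let $L$ be ample, and take $V=\mathcal O\oplus\mathcal O\oplus L$. An isomorphism of schemes $\PP(V)\cong\PP(V^\vee)$ would descend to an automorphism $f$ of the scheme $S$, with $f^*V^\vee\cong V\otimes L'$ for a line bundle $L'$. By Krull--Schmidt, $L'$ would be trivial and $f^*L^{-1}\cong L$, which is impossible. So $n-1$ cannot be replaced by $n-2$ in Theorem~\ref{main}.

If instead $V$ is the universal quotient bundle on $\PP^3$, we obtain the flag varieties $\operatorname{Fl}(1,2;4)$ and $\operatorname{Fl}(1,3;4)$. Both are Fano of Picard rank $2$. They are not isomorphic, since the first has an extremal contraction onto the fourfold $\operatorname{Gr}(2,4)$, whereas both extremal contractions of the second are onto $\PP^3$.
\end{Ex}

\end{document}
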